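\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\covgon}{cov.gon}
\DeclareMathOperator{\covgen}{cov.gen}
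\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\LG}{LG}

\begin{document}

\title{Curves through a general point of $\cM_g$ and $\cA_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for large $g$ the covering gonality, and hence the degree of irrationality, of each of the moduli spaces $\cM_g$ and $\cA_g$ is at least a fixed multiple of its dimension. We also show that the covering genus of $\cM_g$ grows at least quadratically in $g$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cM_g$ be the coarse moduli space of smooth complex curves of genus $g$, and let $\cA_g$ be that of principally polarized abelian varieties of dimension $g$. Both are unirational for small $g$. The situation for large $g$ is the opposite.

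\begin{thm}[\cite{HM,EH,Tai}]
The space $\cM_g$ is of general type for $g\ge 24$, and $\cA_g$ is of general type for $g\ge 9$.
\end{thm}

In particular, no rational curve passes through a very general point of either space. The following invariants measure how complicated a curve through such a point has to be.

\begin{definition}
The \emph{covering gonality} $\covgon(X)$ of a variety $X$ is the least gonality of the normalization of an irreducible curve through a very general point of $X$. The \emph{covering genus} $\covgen(X)$ is the least geometric genus of such a curve. The \emph{degree of irrationality} $\irr(X)$ is the least degree of a dominant rational map $X\dashrightarrow\PP^{\dim X}$.
\end{definition}

One has $\covgon(X)\le\irr(X)$. Donagi posed the problem of bounding these invariants for $\cM_g$ and $\cA_g$ \cite[Problem 4.4]{BDELU}. Agostini, Barros and Lai noted that the only lower bound known to them for $\covgon(\cM_g)$ was $2$, and asked the following.

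\begin{question}[{\cite[Section 1]{ABL}}]
Does $\covgon(\cM_g)$ tend to infinity with $g$?
\end{question}

Brunebarbe \cite{Bru} proved lower bounds for gonality that grow with a level structure, but they give nothing in level one. For the covering genus, Farkas recently obtained a linear bound.

\begin{thm}[{\cite[Theorem 1.2]{Far}}]\label{thm:farkas}
One has $\covgen(\cM_g)\ge(1-o(1))g$.
\end{thm}

A bound on the genus does not bound the gonality from below. Our first result answers the question above and makes the bound of Theorem \ref{thm:farkas} quadratic.

\begin{thm}\label{thm:M}
There is an absolute constant $c>0$ such that, for all sufficiently large $g$,
$$\irr(\cM_g)\ge\covgon(\cM_g)\ge cg\qquad\text{and}\qquad\covgen(\cM_g)\ge cg^2.$$
\end{thm}

The proof occupies Section \ref{sec:M}. Both bounds come from one estimate, Proposition \ref{prop:diag}, for the intersection of a curve in $C\times C$ with the diagonal, where $C$ is a covering curve. Controlling gonality in this way goes back to the Castelnuovo--Severi inequality. Hwang--To \cite{HT} and Bakker--Tsimerman \cite{BT} derive such estimates from a large injectivity radius, which is not available here. We use instead the fact that $C$ moves. This places suitable projections of the bicanonical curves parametrized by $C$ in a single projective space. Two of them coincide over the diagonal, and each coincidence costs a multiple of $g$ in the degree of a vector bundle.

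Our second result concerns abelian varieties.

\begin{thm}\label{thm:A}
For all sufficiently large $g$,
$$\irr(\cA_g)\ge\covgon(\cA_g)>g^2/2400.$$
\end{thm}

This is shown in Section \ref{sec:A}. We construct twisted logarithmic forms that vanish along the diagonal to order proportional to $g^2$. That they are not identically zero follows from the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite{MPT}, which we use in the spirit of \cite{ACZ}.

We do not claim that these orders of growth are optimal. The upper bound for $\covgon(\cM_g)$ recorded in \cite{ABL} is a Hurwitz number, which grows faster than exponentially.

\begin{notation}
All varieties are complex, and $g$ is sufficiently large. We write $x\ll y$ if $x\le Ay$ for an absolute constant $A$. We put $\ee(x)=\exp(2\pi ix)$ and write $\|x\|$ for the distance from $x$ to $\Z$.

We use the standard properties of vector bundles on curves \cite[Chapter 6]{Laz}. Nefness is preserved by pullbacks, quotients and tensor operations. A subsheaf of a nef bundle $V$ has degree at most $\deg V$. The least Harder--Narasimhan slope satisfies $\mu_{\min}(\Sym^mV)=m\,\mu_{\min}(V)$.
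\end{notation}

\section{Log differentials on covering families}\label{sec:fam}

Let $M$ be $\cM_g$ or $\cA_g$, and let $n=\dim M$. A \emph{covering family} consists of a smooth variety $B$ of dimension $n-1$, a smooth projective family of connected curves $\cC\to B$, and a dominant rational map $\varphi:\cC\dashrightarrow M$ which maps a general fiber birationally onto its image. The covering gonality and the covering genus are both computed by such families, cf.\ \cite[Section 1]{BDELU}.

We freely replace $B$ by a variety \'etale over it. Then finitely many given points, finite covers and maps to $\PP^1$ of the geometric generic fiber all extend over $B$. The points become disjoint sections and the covers become smooth families. Once all such choices are made, $C=\cC_b$ denotes a general fiber, $h$ its genus, and $U$ the cotangent space of $B$ at $b$. If $\cS$ is a union of disjoint sections and $S=\cS\cap C$, there is an exact sequence
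\begin{equation}\label{eq:cot}
0\to U\otimes\cO_C\to\Omega^1_\cC(\log\cS)|_C\to K_C(S)\to0.
\end{equation}

Let $S_\varphi$ be the finite set of points of $C$ near which $\varphi$ has no holomorphic lift to Teichm\"uller space, respectively to Siegel space $\HH_g$. Adding a level $3$ structure gives a Galois cover $\rho:\cC'\to\cC$, with group $G$, that is branched only along the sections through $S_\varphi$. Degrees and orders of vanishing on $C'=\cC'_b$ are always normalized so that pullback from $C$ preserves them.

If $M=\cM_g$, then $\cC'$ carries a $G$-equivariant family of stable curves $f:\mathcal X\to\cC'$, and we put $\cV=f_*\omega_f^{2}$. If $M=\cA_g$, then $\cC'$ carries a semiabelian scheme. The group $G$ acts on its Hodge bundle $E$ up to sign, and we put $\cV=\Sym^2E$. In both cases, whenever $S\supset S_\varphi$, the Kodaira--Spencer map is a $G$-equivariant homomorphism
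$$\theta:\cV\to\rho^*\Omega^1_\cC(\log\cS).$$
It is generically an isomorphism because $\varphi$ is dominant. The Hodge bundle and the bundles $f_*\omega_f^j$ are nef on $C'$, see for instance \cite{Kol}. We write $\lambda$ for the degree of the Hodge bundle. Since $\varphi$ is not constant on $C$, we have $\lambda>0$.

\begin{definition}
Let $\sigma$ be a linear automorphism of finite order with eigenvalues $\ee(a_j)$, where $0\le a_j<1$. We put
$$\age(\sigma)=\sum a_j,\qquad|\sigma|=\sum\|a_j\|,\qquad r(\sigma)=\#\{j:a_j\ne0\}.$$
Note that $|\sigma|\le\age(\sigma)$, $|\sigma^{-1}|=|\sigma|$, and $|\sigma^m|\le m|\sigma|$ for $m\ge1$.
\end{definition}

The next lemma is the computation behind the Reid--Tai criterion.

\begin{lemma}\label{lem:local}
Let $\sigma$ generate a cyclic group of order $e$ acting on a small polydisc with coordinates $(u,b_1,\dots,b_{n-1})$ by $\sigma^*u=\ee(1/e)u$ and $\sigma^*b_i=b_i$. Let $\theta$ be an equivariant map from an equivariant vector bundle to the sheaf of $1$-forms with a log pole along $u=0$. Then the bundle has a frame $(s_j)$ with $\sigma^*s_j=\ee(a_j)s_j$ and $0\le a_j<1$. For any such frame, $\theta(s_j)$ is $u^{ea_j}$ times a log form pulled back from the quotient.
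\end{lemma}

\begin{proof}
Extend an eigenbasis of the central fiber and average. The forms $du/u,db_1,\dots,db_{n-1}$ are a frame pulled back from the quotient. The coefficients of $\theta(s_j)$ in this frame are eigenfunctions with eigenvalue $\ee(a_j)$.
\end{proof}

Finally, let $\pi:C\to\PP^1$ have degree $k\ge2$ and ramification indices $e_p$. Write $C\times_{\PP^1}C=\Delta\cup\Gamma_\pi$, where $\Delta$ is the diagonal. The curve $\Gamma_\pi$ has degree $k-1$ over each factor. If $\pi=t^{e_p}$ near $p$, the branches of $\Gamma_\pi$ through $(p,p)$ are $t_2=\zeta t_1$, where $\zeta^{e_p}=1$ and $\zeta\ne1$. Hence
\begin{equation}\label{eq:beta}
\beta:=\Gamma_\pi\cdot\Delta=\sum_p(e_p-1)=2h-2+2k.
\end{equation}

\section{The moduli space of curves}\label{sec:M}

\subsection{Automorphisms of stable curves}

For an automorphism $\sigma$ of a stable curve $X$, the numbers $\age(\sigma)$, $|\sigma|$ and $r(\sigma)$ refer to its action on $H^0(X,\omega_X^2)$.

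\begin{lemma}\label{lem:aut}
Let $\sigma$ be an automorphism of a stable curve $X$ of genus $g\ge9$.
\begin{enumerate}
\item We have $r(\sigma)\ll|\sigma|$.
\item If $|\sigma|<2$, then $\ord(\sigma)\ll1$. If moreover $X$ is smooth, then $\sigma=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_v$ be the components of the normalization, $g_v$ their genera, and $D_v\subset X_v$ the preimage of the nodes. Quadratic residues give an equivariant exact sequence
$$0\to\bigoplus_vH^0(X_v,2K_{X_v}+D_v)\to H^0(X,\omega_X^2)\to\bigoplus_{\text{nodes}}\C\to0,$$
whose last term is a permutation representation. For a $\sigma$-orbit $O$ of components or of nodes, let $V_O$ be the sum of the corresponding summands. Let $d_O$ be its dimension and $\sigma_O$ the action of $\sigma$ on it. Call $O$ \emph{active} unless it is a single node, or a single component on which $\sigma$ is the identity. If $O$ is not active, then $\sigma_O=1$.

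We claim that every active orbit satisfies
\begin{equation}\label{eq:trace}
7|\sigma_O|\ge d_O-\operatorname{Re}\tr\sigma_O\ge\tfrac23d_O-2.
\end{equation}
The first inequality holds because $1-\cos2\pi a\le7\|a\|$. If $O$ has more than one element, the trace is zero. Otherwise $O=\{X_v\}$, and $H^1(2K_{X_v}+D_v)=0$ by stability. By the holomorphic Lefschetz formula, the trace is a sum over the fixed points, of which there are at most $2g_v+2$. A fixed point with rotation number $\epsilon$ contributes $\epsilon/(1-\epsilon)$ if it lies on $D_v$, and $\epsilon^2/(1-\epsilon)$ otherwise. Both have real part at most $1/2$. Thus $\operatorname{Re}\tr\sigma_O\le g_v+1\le d_O/3+2$, which proves the claim.

We also use that a stable pair $(X_v,D_v)$ with $3g_v-3+\deg D_v$ bounded has an automorphism group of bounded order.

For (1), let $O$ be active. If $d_O\ge6$, then $d_O\le21|\sigma_O|$ by \eqref{eq:trace}. If $0<d_O\le5$, then $\sigma_O$ has bounded order, so again $r(\sigma_O)\ll|\sigma_O|$. Now sum over $O$.

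For (2), the inequality \eqref{eq:trace} gives $d_O<24$ for every active orbit. If $X$ is smooth, then $3g-3\ge24$ forces $\sigma=1$. In general, every orbit of nodes has length less than $24$. So $\sigma_1=\sigma^{2\cdot23!}$ fixes every branch at every node, and hence every component. Since $|\sigma_1|\ll1$, the inequality \eqref{eq:trace} for $\sigma_1$ bounds $3g_v-3+\deg D_v$ for each component on which $\sigma_1$ acts nontrivially. Hence $\sigma_1$, and with it $\sigma$, has bounded order.
\end{proof}

\subsection{The conormal sheaf}

Fix a covering family of $\cM_g$ and take $S=S_\varphi$. Let $\delta$ be the degree of the boundary on $C'$ and put $\kappa=12\lambda-\delta$. Both numbers are nonnegative. Define vector bundles on $C$ by
$$V_m=(\rho_*f_*\omega_f^{2m})^G|_C.$$
They come with multiplication maps $\Sym^mV_1\to V_m$. Moreover $\rho^*V_m$ is a subsheaf of full rank of the nef bundle $f_*\omega_f^{2m}|_{C'}$, which has rank $(4m-1)(g-1)$ and degree $\lambda+\binom{2m}2\kappa$.

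Taking invariants of $\theta$ gives an injection $V_1\to\Omega^1_\cC(\log\cS)|_C$, still denoted by $\theta$. Put
$$N=\ker(V_1\to K_C(S)),\qquad\nu=-\deg N.$$
By \eqref{eq:cot}, the map $\theta$ embeds $N$ in $U\otimes\cO_C$ as a subsheaf of full rank $3g-4$. In particular $\nu\ge0$.

\begin{proposition}\label{prop:conormal}
We have $h\ge2$ and $\lambda+\kappa+\nu\ll h-1$.
\end{proposition}

The bounds for $\lambda$ and $|S|$ in the following proof were obtained, with explicit constants, by Farkas \cite[Theorem 3.7]{Far}. We give the whole argument because we also need the bound for $\nu$.

\begin{proof}
We have $K_{\overline\cM_g}=13\lambda-2\delta_0-3\delta_1-2\sum_{i\ge2}\delta_i$, and pluricanonical forms on the smooth locus of $\overline\cM_g$ extend to any resolution \cite{HM}. For large $g$, a Brill--Noether or Petri divisor gives an effective class $s\lambda-\delta_0-\sum_{i\ge1}c_i\delta_i$ with $s\le25/4$ and all $c_i\ge3/2$ \cite{EH}. Hence $K_{\overline\cM_g}-\lambda/2$ is $\Q$-effective. The class $\lambda$ is semiample. So, for sufficiently divisible $m$, pulling back $m$-canonical forms to $\cC$ and restricting them to $C$ gives a subsystem of $|mK_C|$ whose moving part has degree $m\lambda/2$. Thus $0<\lambda\le4(h-1)$. It follows that $h\ge2$ and $\kappa,\delta\ll h-1$.

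For $p\in S$, choose a point $p'\in C'$ above $p$. Let $X_p$ be the stable curve over $p'$ and $\delta_p$ the contribution of $p$ to $\delta$. Let $e$ be the order of the inertia group at $p'$, and choose its generator as in Lemma \ref{lem:local}. This generator induces an automorphism $\sigma_p$ of $X_p$. The classifying map from a neighborhood of $p'$ to the universal deformation space of $X_p$ is equivariant. It therefore factors through the cyclic cover of degree $\ord(\sigma_p)$ of a neighborhood of $p$. Hence either $X_p$ is singular and $\delta_p\ge1/\ord(\sigma_p)$, or $X_p$ is smooth and $\sigma_p\ne1$. By Lemma \ref{lem:aut}(2), the set $S'=\{p\in S:|\sigma_p|<2\}$ satisfies
$$|S'|\ll\delta\ll h-1.$$

In the notation of Lemma \ref{lem:local}, the bundle $V_1$ is generated near $p$ by the $s_j$ with $a_j=0$ and the $u^{e(1-a_j)}s_j$ with $a_j\ne0$. Therefore
\begin{equation}\label{eq:V1}
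\deg V_1=\lambda+\kappa-\sum_{p\in S}\bigl(r(\sigma_p)-\age(\sigma_p)\bigr).
\end{equation}
The generators of the second kind are sent by $\theta$ to forms vanishing at $p$. So $\det\theta$ vanishes at $p$ to order at least $r(\sigma_p)$, and
$$2h-2+|S|\ge\deg V_1+\sum r(\sigma_p)\ge\sum\age(\sigma_p)\ge\sum|\sigma_p|.$$
Since $|S|\le|S'|+\frac12\sum|\sigma_p|$, we get $\sum|\sigma_p|\ll h-1$ and $|S|\ll h-1$. Finally, \eqref{eq:V1} and Lemma \ref{lem:aut}(1) give
$$\nu\le2h-2+|S|-\deg V_1\le2h-2+|S|+\sum r(\sigma_p)\ll h-1.\qedhere$$
\end{proof}

\subsection{Intersections with the diagonal}

We need a variant of Castelnuovo's argument for the union of two curves.

\begin{lemma}\label{lem:hilb}
Let $Y_1\ne Y_2$ be irreducible nondegenerate curves in $\PP^{w-1}$, $w\ge4$, of degrees $d_1\le d_2\le2(w-1)$. The forms of degree $15$ vanishing on $Y_1$ restrict to a space of dimension at least $w-1$ on $Y_2$.
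\end{lemma}

\begin{proof}
Let $Y=Y_1\cup Y_2$ and let $Z$ be a general hyperplane section of $Y$. It consists of $d_1+d_2$ distinct points. By the general position theorem \cite[Chapter III]{ACGH}, any $w-1$ points of $Z\cap Y_i$ are linearly independent. So $Z$ is a union of four linearly independent sets.

Let $z\in Z$ and let $T$ be one of these sets. Then $T\setminus\{z\}$ is a union of two subsets neither of which has $z$ in its span. Indeed, if $z$ lies in the span of $T\setminus\{z\}$, its expression involves at least two points, and we put these in different subsets. Hence $Z\setminus\{z\}$ is covered by eight hyperplanes missing $z$. The Hilbert function of $Z$ therefore satisfies $H_Z(j)=d_1+d_2$ for $j\ge8$.

Since $H_Y(j)-H_Y(j-1)\ge H_Z(j)$, we get $H_Y(15)\ge1+16d_1$. On the other hand $H_{Y_1}(15)\le1+15d_1$. The dimension in question is $H_Y(15)-H_{Y_1}(15)\ge d_1\ge w-1$.
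\end{proof}

\begin{proposition}\label{prop:diag}
Let $\Gamma$ be a smooth connected projective curve and let $p_1,p_2:\Gamma\to C$ be distinct nonconstant morphisms. Put $d=\deg p_1+\deg p_2$ and $D=(p_1,p_2)^*\Delta$. Then
$$g\deg D\le d\,(\lambda+435\kappa+3540\nu).$$
\end{proposition}

\begin{proof}
The maps $p_1$ and $p_2$ agree on the scheme $D$. For a vector bundle $V$ on $C$, let $V^\sharp\subset p_1^*V\oplus p_2^*V$ be the sheaf of pairs of sections that agree on $D$. Then
$$\deg V^\sharp=d\deg V-\rk V\cdot\deg D.$$
Consider the map
$$N^\sharp\to U\otimes\cO_\Gamma(-D),\qquad(s_1,s_2)\mapsto\theta(s_1)-\theta(s_2).$$
Its image has rank $3g-4$, and hence degree at most $-(3g-4)\deg D$. So its kernel $W_0$ satisfies
$$\rk W_0=3g-4,\qquad\deg W_0\ge-d\nu.$$
Both projections $W_0\to p_i^*N$ are injective. In particular $W_0$ embeds in $U\otimes\cO_\Gamma$, and all its subsheaves have nonpositive degree.

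Let $W$ be the largest step of the Harder--Narasimhan filtration of $W_0$ all of whose slopes are at least $-2d\nu/g$. The quotient $W_0/W$ has degree at least $-d\nu$. If it is nonzero, its slope is less than $-2d\nu/g$, so its rank is less than $g/2$. Thus
$$w:=\rk W\ge2g,\qquad\mu_{\min}(W)\ge-2d\nu/g.$$
Let $Q$ be the image of the multiplication map $\Sym^{15}W\to V_{15}^\sharp$. It has rank at most $118g$ and slope at least $-30d\nu/g$, so
\begin{equation}\label{eq:lower}
\deg Q\ge-3540\,d\nu.
\end{equation}

Let $Q'$ be the kernel of $Q\to p_1^*V_{15}$. We claim that $\rk Q'\ge g$. Let $y\in\Gamma$ be general, and let $X_1,X_2$ be the smooth curves parametrized by $p_1(y),p_2(y)$. They are not isomorphic, because $\varphi|_C$ is birational onto its image. The fiber $W_y$ embeds in $H^0(X_i,2K_{X_i})$ for both $i$. It therefore maps $X_1$ and $X_2$ onto nondegenerate curves $Y_1$ and $Y_2$ in the same space $\PP^{w-1}$, of degree at most $4g-4$. Since $\deg Y_i\ge w-1>2g-2$, the maps $X_i\to Y_i$ are birational. Hence $Y_1\ne Y_2$. Exchanging $p_1$ and $p_2$ at the outset if necessary, we may assume $\deg Y_1\le\deg Y_2$. The claim now follows from Lemma \ref{lem:hilb}.

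After pulling back to a cover of $\Gamma$ on which $p_i$ lifts to $C'$, nefness shows that every subsheaf of $p_i^*V_{15}$ has degree at most $(\lambda+435\kappa)\deg p_i$. Now $Q/Q'\subset p_1^*V_{15}$, while $Q'\subset p_2^*V_{15}(-D)$ by the definition of $V_{15}^\sharp$. Therefore
$$\deg Q\le d(\lambda+435\kappa)-g\deg D.$$
Together with \eqref{eq:lower}, this proves the proposition.
\end{proof}

Let $F_1$ and $F_2$ be the classes of the fibers of the two projections of $C\times C$.

\begin{corollary}\label{cor:nef}
There is an absolute constant $A$ such that, with $\ell=A(h-1)/g$, the class $L=\ell(F_1+F_2)-\Delta$ is nef on $C\times C$.
\end{corollary}

\begin{proof}
By Propositions \ref{prop:conormal} and \ref{prop:diag}, we can choose $A$ so that $L$ is nonnegative on every irreducible curve other than $\Delta$ and the fibers. Applying this to a general member of a large multiple of the ample class $F_1+F_2$ gives $\ell\ge1$. Hence $L\cdot F_i=\ell-1\ge0$. Finally $L\cdot\Delta=2\ell+2h-2>0$.
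\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:M}]
Let $\pi:C\to\PP^1$ have degree $k$. Then $k\ge2$, since $h\ge2$. By Corollary \ref{cor:nef} and \eqref{eq:beta},
$$0\le L\cdot\Gamma_\pi=2\ell(k-1)-(2h-2+2k).$$
Hence $k-1>(h-1)/\ell=g/A$.

A nef class has nonnegative self-intersection, so
$$0\le L^2=2\ell^2-4\ell-(2h-2).$$
Thus $h-1\le\ell^2=A^2(h-1)^2/g^2$, which gives $h-1\ge g^2/A^2$. Both bounds hold for every covering family.
\end{proof}

\section{The moduli space of abelian varieties}\label{sec:A}

Fix a covering family of $\cA_g$ and a finite $B$-morphism $\pi:\cC\to\PP^1\times B$ of degree $k$. Let $S$ be the union of $S_\varphi$ and the set of ramification points of $\pi$ on $C$. We regard $\HH_g$ as an open subset of the Grassmannian $\LG$ of Lagrangian subspaces of $\C^{2g}$. Let $\GG\subset\Sp_{2g}(\mathbb R)$ be the subgroup of real multiples of rational matrices. It acts on $\Sym^2\Q^{2g}$.

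\subsection{Local symmetries}\label{sub:local}

Let $p\in S$. Choose coordinates $(t,b)$ near $p$ in which $\cS$ is $t=0$ and $\pi$ is $(t^{e_p},b)$. Write $t=\ee(z)$ and lift $\varphi$ to a map $\tau(z,b)$ with values in $\HH_g$. Its monodromy $T_p\in\Sp_{2g}(\Z)$ is defined up to sign and is quasi-unipotent. We have $T_p=\pm1$ if and only if $p\notin S_\varphi$.

Call $\zeta=\ee(j/e_p)$ a \emph{Hecke root} if $\tau(z+j/e_p,b)=\gamma\,\tau(z,b)$ identically for some $\gamma\in\GG$. The Hecke roots form a group, whose order we denote by $e'_p$. Write
$$\tau(z+1/e'_p,b)=\gamma_p\,\tau(z,b).$$
The image of $\tau$ contains an open set, so $\gamma_p$ is unique up to sign and $\gamma_p^{e'_p}=\pm T_p$. In the Jordan decomposition $\gamma_p=\gamma_s\gamma_u$, the element $\gamma_s$ therefore has finite order. Put
$$S_0=\{p\in S:\gamma_s\ne\pm1\},\qquad S_\infty=\{p\in S:\gamma_s=\pm1,\ \gamma_u\ne1\}.$$
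If $p\notin S_0\cup S_\infty$, then $\gamma_p=\pm1$. In that case $p\notin S_\varphi$, and $e'_p=1$ because $\varphi|_C$ is birational onto its image.

Let $u=\ee(z/e_0)$ be a coordinate on $\cC'$ at a point $p'$ above $p$. By the nilpotent orbit theorem \cite{Sch},
$$\Psi=\exp(-e'_pz\log\gamma_u)\,\tau(z,b)$$
is a holomorphic function of $(u,b)$ with values in $\LG$, also at $u=0$. Near $p'$, the bundle $E$ is the pullback of the tautological bundle under $\Psi$. The substitution $z\mapsto z+1/e'_p$ multiplies $u$ by $\ee(1/(e_0e'_p))$ and replaces $\Psi$ by $\gamma_s\Psi$. So this rotation lifts to an automorphism of $E$ of finite order near $p'$, and Lemma \ref{lem:local} applies to $\theta$ with $e=e_0e'_p$. Let $\sigma_p$ be the induced automorphism of $\Sym^2E_{p'}$ and put $r_p=r(\sigma_p)$. Note that $r_p=0$ unless $p\in S_0$.

\begin{lemma}\label{lem:sym}
If $p\in S_0$, then $g-1\le r_p\le19|\sigma_p|$.
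\end{lemma}

\begin{proof}
Let $\ee(a_1),\dots,\ee(a_g)$ be the eigenvalues of $\gamma_s$ on the Lagrangian subspace $E_{p'}$. Up to inversion, those of $\sigma_p$ are $\ee(a_i+a_j)$ for $i\le j$.

Suppose that $2a_i\notin\Z$ for some $i$. Then for each $j$ one of $a_i+a_j$ and $2a_j$ is not an integer, so $r_p\ge g$. Otherwise all $\ee(a_j)$ are $\pm1$ and both signs occur, so $r_p\ge g-1$.

The eigenvalues of $\gamma_s$ on $\Sym^2\C^{2g}$ are $\ee(\pm(a_i+a_j))$ for $i\le j$, and $\ee(a_i-a_j)$ for all $i,j$. They are the roots of a rational polynomial. So the product of $1-\epsilon$ over the eigenvalues $\epsilon\ne1$ is a nonzero integer. There are at least $2r_p$ such eigenvalues, and the inequality of arithmetic and geometric means gives
$$2r_p\le\sum_\epsilon|1-\epsilon|\le2\pi\Bigl(2|\sigma_p|+\sum_{i,j}\|a_i-a_j\|\Bigr).$$
Averaging $\|a_i-a_j\|\le\|a_i+a_l\|+\|a_j+a_l\|$ over $l$ shows that the last sum is at most $4|\sigma_p|$. Hence $r_p\le6\pi|\sigma_p|$.
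\end{proof}

\begin{lemma}\label{lem:count}
We have $|S_\infty|\le108\lambda/g$ and
$$g\lambda+\frac1{38}\sum_{p\in S_0}e'_pr_p\le2h-2.$$
In particular $h\ge2$ and $|S_0|+|S_\infty|\le2h-2$.
\end{lemma}

\begin{proof}
By Tai's method, the effective slope of $\cA_g$ is at most $4\pi^2\exp(1)/g$; see \cite[Theorem 5.19]{Gru} and \cite[Theorem 1.2]{BG}. So there is a nonzero Siegel modular form $\sum c(T)\,\ee(\tr T\tau)$ of level one and weight $w$, and a number $\mu>0$, such that $w/\mu\le108/g$ and $x^tTx\ge\mu$ whenever $c(T)\ne0$ and $0\ne x\in\Z^g$.

At $p\in S_\infty$ the monodromy is, up to sign, unipotent and nontrivial. In a suitable symplectic basis, $\tau$ is the sum of $zR$ and a holomorphic function of $(t,b)$. Here $R$ is an integral symmetric matrix which is zero outside a positive definite block of some size $j\ge1$. If $c(T)\ne0$ and $T'$ is the corresponding block of $T$, then
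$$\tr TR\ge j(\det T')^{1/j}\ge\mu.$$
The first step is the inequality of arithmetic and geometric means, and the second is Minkowski's theorem (compare \cite{BC}). So the modular form defines a nonzero section of $(\det E)^w$ on $C'$ that vanishes to order at least $\mu$ over each point of $S_\infty$. This gives $\mu|S_\infty|\le w\lambda$, which is the first assertion.

The map $\theta$ has poles only over $S_0\cup S_\infty$. By Lemmas \ref{lem:local} and \ref{lem:sym}, its determinant vanishes over $p\in S_0$ to order at least $e'_p|\sigma_p|\ge e'_pr_p/19$. Since $\deg\Sym^2E=(g+1)\lambda$, we obtain
$$2h-2+|S_0|+|S_\infty|\ge(g+1)\lambda+\frac1{19}\sum_{p\in S_0}e'_pr_p.$$
For $g\ge108$ we have $|S_\infty|\le\lambda$ and, by Lemma \ref{lem:sym}, $|S_0|\le\frac1{38}\sum e'_pr_p$. The remaining assertions follow.
\end{proof}

\subsection{Transversality}

Let $Y$ be the normalization of a component of $\cC\times_{\PP^1\times B}\cC$ other than the diagonal. We may assume that $Y\to B$ is a smooth family of connected curves. Let $Y'\to Y$ be a finite cover on which both projections $p_1,p_2$ lift to $\cC'$. Denote the two pullbacks of $E$ and $\theta$ by $E_i$ and $\theta_i$.

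We call $Y$ a \emph{Hecke component} if local lifts $\tau_1,\tau_2$ of its two maps to $\cA_g$ satisfy $\tau_2=\gamma\tau_1$ for some $\gamma\in\GG$. By analytic continuation, this can be tested on any open set. In particular, the branch $t_2=\zeta t_1$ at a point $p$ lies on a Hecke component exactly when $\zeta$ is a Hecke root.

\begin{thm}[{\cite[Theorem 1.1]{MPT}}]\label{thm:AS}
Let $\mathcal D\to X$ be the uniformization of a connected Shimura variety, and let $W\subset\mathcal D\times X$ be an irreducible algebraic subvariety. Let $Z$ be a component of the intersection of $W$ with the graph of the uniformization. If $\dim W<\dim Z+\dim X$, then the image of $Z$ in $X$ lies in a proper weakly special subvariety.
\end{thm}

Let $m$ be the largest integer such that $q:=m(m+1)$ is at most $n=g(g+1)/2$.

\begin{proposition}\label{prop:trans}
If $Y$ is not a Hecke component, then for a general point $y\in Y'$ and general $m$-dimensional subspaces $L_i\subset E_{i,y}$, the map
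$$\theta_1+\theta_2:\Sym^2L_1\oplus\Sym^2L_2\to\Omega^1_{Y',y}$$
is injective.
\end{proposition}

\begin{proof}
Take a small ball $Y^\circ\subset Y'$ on which $\tau_1$ and $\tau_2$ are open embeddings. Injectivity is an open condition, so it suffices to find one suitable triple $(y,L_1,L_2)$ with $y\in Y^\circ$.

For $\Lambda\in\LG$, the locus $\Sigma_\Lambda=\{F\in\LG:\dim(F\cap\Lambda)=m\}$ is smooth of codimension $q/2$. Its conormal space at $F$ is $\Sym^2(F\cap\Lambda)\subset\Sym^2F$. Consider the manifold
$$I=\{(y,\Lambda_1,\Lambda_2)\in Y^\circ\times\LG\times\LG:\tau_i(y)\in\Sigma_{\Lambda_i}\text{ for }i=1,2\}.$$
It is a fiber bundle over $Y^\circ$, of total dimension $3n-q$. The projection $I\to\LG\times\LG$ is submersive at $(y,\Lambda_1,\Lambda_2)$ if and only if $(\tau_1,\tau_2)$ is transverse to $\Sigma_{\Lambda_1}\times\Sigma_{\Lambda_2}$ at $y$. This holds if and only if the map in the statement is injective for $L_i=\tau_i(y)\cap\Lambda_i$.

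Suppose that the projection is nowhere submersive. On the open set where its rank is maximal, its fibers are manifolds of dimension greater than $n-q\ge0$. Choose a point of this open set such that both $\tau_i(y)$ are Hodge generic and $\tau_2(y)\notin\GG\tau_1(y)$. Since $Y$ is not a Hecke component, this excludes only countably many proper analytic subsets of $Y^\circ$. Let $Z\subset Y^\circ$ be the germ of the fiber through the chosen point.

Let $X=\cA_g(3)\times\cA_g(3)$, and let $\overline Y\subset X$ be the Zariski closure of the image of $Y^\circ$. It has dimension $n$. The graph of $Z$ lies in $\overline\Sigma_{\Lambda_1}\times\overline\Sigma_{\Lambda_2}\times\overline Y$, whose dimension is
$$3n-q<\dim Z+\dim X.$$
By Theorem \ref{thm:AS}, the image of $Z$ lies in a proper weakly special subvariety of $X$.

Every automorphism of $\mathfrak{sp}_{2g}$ over $\Q$ is conjugation by a rational symplectic similitude. So Goursat's lemma and the choice of $y$ show that the Hodge group of $(\tau_1(y),\tau_2(y))$ is $\Sp_{2g}\times\Sp_{2g}$. The weakly special subvarieties through such a point come from normal subgroups \cite[Section 4]{Moo}. Hence the proper ones lie in a fiber of one of the two projections. This is a contradiction, because $\dim Z>0$ and both $\tau_i$ are embeddings.
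\end{proof}

\subsection{Vanishing along the diagonal}

Let $\Gamma=Y_b$, and let $S_\Gamma$ be the set $p_1^{-1}(S)\cup p_2^{-1}(S)$. Put
$$d=\binom{2m-g+1}2.$$
Since $m=g/\sqrt2+O(1)$ and $(\sqrt2-1)^2/2>1/12$, we have $d\ge g^2/12$ for large $g$.

\begin{proposition}\label{prop:vanish}
If $Y$ is not a Hecke component, then
$$\sum_{y\in\Gamma,\ p_1(y)=p_2(y)}\max\bigl(d-r_{p_1(y)},0\bigr)\le\deg K_\Gamma(S_\Gamma).$$
\end{proposition}

\begin{proof}
Let $\Omega$ be the pullback to $Y'$ of the sheaf of $1$-forms on $Y$ with log poles along the sections through $S_\Gamma$. The maps $\theta_i$ take values in $\Omega$. Let $P_i\subset\bigwedge^{q/2}\Sym^2E_i$ be the subbundle spanned in each fiber by the lines $\det\Sym^2L$, where $\dim L=m$. It is associated with a subrepresentation of $\mathrm{GL}_g$. It is therefore a direct summand, and is nef on $\Gamma'=Y'_b$. The exterior product gives a map
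$$\eta:P_1\otimes P_2\to\textstyle\bigwedge^q\Omega,$$
which is nonzero on $\Gamma'$ by Proposition \ref{prop:trans}.

Let $y\in\Gamma$ satisfy $p_1(y)=p_2(y)=p$. Near $y$, the variety $Y$ has coordinates $(t,b)$ in which $p_1=(t,b)$ and $p_2=(\zeta t,b)$. We work near a point of $Y'$ above $y$. Composing one lift with an element of $G$, we may assume that both lifts land near the same point $p'\in\cC'$. Choose a frame of $E$ near $p'$ consisting of eigenvectors for the rotation of Section \ref{sub:local}. It identifies both $E_1$ and $E_2$ with the trivial bundle with fiber $E_{p'}$.

If $s\in\Sym^2E_{p'}$ is fixed by $\sigma_p$, then Lemma \ref{lem:local} gives
$$\theta(s)=\alpha_0(t,b)\,\frac{dt}t+\sum_i\alpha_i(t,b)\,db_i$$
with holomorphic coefficients $\alpha_i$. Hence $\theta_2(s)-\theta_1(s)$ is divisible by $t$ in $\Omega$.

Now let $L_1,L_2\subset E_{p'}$ be any subspaces of dimension $m$. They meet in dimension at least $2m-g$. So $\Sym^2(L_1\cap L_2)$ contains a subspace $J$ of dimension at least $d-r_p$ on which $\sigma_p$ is trivial. Extend one basis of $J$ to bases of $\Sym^2L_1$ and of $\Sym^2L_2$. In the exterior product of their images, we may replace $\theta_2(s)$ by $\theta_2(s)-\theta_1(s)$ for each basis vector $s$ of $J$. This product is therefore divisible by $t^{\dim J}$. Such products generate the image of $\eta$.

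Let $D$ be the divisor on $\Gamma$ with coefficient $\max(d-r_{p_1(y)},0)$ at each point $y$ as above. We have shown that $\eta|_{\Gamma'}$ factors through $\bigwedge^q\Omega\otimes\cO(-D)$. By \eqref{eq:cot} for the family $Y\to B$, the bundle $\bigwedge^q\Omega|_{\Gamma'}$ has a filtration whose quotients are pullbacks of $\cO_\Gamma$ and $K_\Gamma(S_\Gamma)$. So the nef bundle $P_1\otimes P_2$ has a nonzero map to the pullback of $\cO_\Gamma(-D)$ or of $K_\Gamma(S_\Gamma-D)$. That line bundle must have nonnegative degree. Since $h\ge2$, we have $\deg K_\Gamma>0$, and the assertion follows in both cases.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Suppose that $k\le g^2/2400$. By Lemma \ref{lem:count} we have $h\ge2$, so $k\ge2$. By \eqref{eq:beta}, the curve $\Gamma_\pi$ has $\beta\ge2h-2$ branches through the diagonal. We discard two kinds of branches, and estimate their numbers with Lemmas \ref{lem:sym} and \ref{lem:count}.

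First, the number of branches lying on Hecke components is at most
$$\sum_{p\in S_0}e'_p+k|S_\infty|\le\frac{38\beta}{g-1}+\frac{108k\beta}{g^2}\le\Bigl(\frac{38}{g-1}+0.045\Bigr)\beta.$$
Second, there are at most $76\beta/d$ points $p$ with $r_p>d/2$. They carry at most $76k\beta/d\le0.38\,\beta$ branches.

For large $g$, at least $\beta/2$ branches remain. Each of them contributes at least $d/2$ in Proposition \ref{prop:vanish}. Summing over the normalized components $\Gamma$ of $\Gamma_\pi$, we get
$$\frac{\beta d}4\le\sum_\Gamma\deg K_\Gamma(S_\Gamma).$$

On each $\Gamma$, the ramification divisor of $p_1$ is bounded by the pullback under $p_2$ of the ramification divisor of $\pi$. Moreover $|S|\le\beta+|S_0|+|S_\infty|\le2\beta$. Hence
$$\sum_\Gamma\deg K_\Gamma(S_\Gamma)\le(k-1)\bigl(2h-2+\beta+2|S|\bigr)\le6k\beta.$$
It follows that $k\ge d/24\ge g^2/288$, contrary to our assumption.
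\end{proof}

\end{document}
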